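# Constant cycle curves through prescribed points, and the Hodge‑𝒟‑conjecture for all K3 surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Huybrechts' conjecture that every point of a complex projective K3 surface representing the Beauville–Voisin class lies on a constant cycle curve. More generally, every rational equivalence between points of a K3 surface moves in a Lagrangian family. We also use constant cycle curves to prove the Hodge‑𝒟‑conjecture for $\mathrm{CH}^2(X,1)$ of every projective K3 surface and every abelian surface. Chen and Lewis had proved this for general such surfaces.

## 1. Introduction

Let $X$ be a complex projective K3 surface with symplectic form $\omega$. Let $c_X\in \mathrm{CH}_0(X)$ be the class of any point on a rational curve [BV]. A *constant cycle curve* is an integral curve whose points are all rationally equivalent on $X$. Their common class is then $c_X$ [V2, Lemma 2.2]. Huybrechts conjectured that these curves account for all points of class $c_X$ [Huy, Conjecture 2.4].

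**Theorem A.** *Every point $x\in X$ with $[x]=c_X$ lies on a constant cycle curve with a smooth branch at $x$. If $X$ and $x$ are defined over $\overline{\mathbb Q}$, there are infinitely many such curves.*

For $X$ over $\overline{\mathbb Q}$, the Bloch–Beilinson conjecture says that every algebraic point has class $c_X$. Bogomolov asked whether every algebraic point even lies on a rational curve. By Theorem A, **the Bloch–Beilinson conjecture for $X$ is equivalent to Bogomolov's statement with constant cycle curves in place of rational curves.** We do not prove either of these two statements.

The first assertion of Theorem A is a case of a general result. For nonzero integers $n=(n_1,\dots,n_r)$, put
$$Z(n)=\Big\{x\in X^r:\ \sum n_i([x_i]-c_X)=0\Big\}.$$
By Mumford's theorem, subvarieties of $Z(n)$ are isotropic for the symplectic form $\Omega=\sum n_i\,\mathrm{pr}_i^*\omega$. They therefore have dimension at most $r$. We show that this bound is attained at every point.

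**Theorem B.** *Every point of $Z(n)$ lies on an $r$-dimensional subvariety of $X^r$ which is contained in $Z(n)$ and has a smooth branch at that point.*

For $z\in\mathrm{CH}_0(X)$ of degree $k$, let $O_z\subset X^{(k)}$ be the set of effective cycles of class $z$. Following Voisin [V2], $\dim O_z$ denotes the largest dimension of a subvariety in $O_z$.

**Corollary C.** *These orbits are equidimensional: every point of $O_z$ lies on a subvariety of $O_z$ of dimension $\dim O_z$.*

Our other main result concerns relations among rational equivalences. Elements of $\mathrm{CH}^2(X,1)$ are represented by finite sums $\xi=\sum(A_j,f_j)$. Here $A_j\subset X$ is an integral curve, $f_j\in\mathbb C(A_j)^*$, and $\sum\operatorname{div}f_j=0$. Up to a nonzero constant, Beilinson's real regulator is
$$\operatorname{reg}:\mathrm{CH}^2(X,1)\otimes\mathbb R\to H^{1,1}(X,\mathbb R)^\vee,\qquad \operatorname{reg}(\xi)[\eta]=\sum_j\int_{A_j}\log|f_j|\,\eta .$$
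The Hodge‑𝒟‑conjecture for $\mathrm{CH}^2(X,1)$ asserts that this map is surjective. It fails for very general surfaces of large degree in $\mathbb P^3$ [MS].

**Theorem D.** *The map $\operatorname{reg}$ is surjective for every complex projective K3 surface and every complex abelian surface. For a surface defined over $\overline{\mathbb Q}$, cycles defined over $\overline{\mathbb Q}$ suffice.*

In particular, on every K3 surface of Picard number $\rho$, the indecomposable quotient of $\mathrm{CH}^2(X,1)$ has rank at least $20-\rho$.

### Previous results

Huybrechts proved his conjecture for points that are transcendental over a field of definition of $X$ [Huy, Corollary 3.10]. He also proved an analogue over $\overline{\mathbb F}_p$. Density results for points of class $c_X$ and for constant cycle curves are due to Maclean [Mac] and Voisin ([V2] and the appendix of [Huy]). Chen and Gounelas [CG] proved Huybrechts' separate conjecture on the density of constant cycle curves of bounded order. Further constructions appear in [To] and [KT]. None of the complex constructions passes a curve through an arbitrary prescribed point of class $c_X$. To my knowledge, Theorem A was not known for any K3 surface.

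Huang [Hua] computed the orders of elliptic constant cycle curves on Kummer surfaces and showed that all orders occur. A very general point of such a curve lies on no other constant cycle curve. So the order of the curve in Theorem A cannot in general be bounded in terms of $X$.

Chen and Lewis [CL] proved surjectivity of $\operatorname{reg}$ for K3 and abelian surfaces that are general in the real analytic Zariski topology. Sasaki [Sa] gave explicit cycles on very general members of a family of quartics. These degeneration arguments leave an undetermined exceptional locus. Theorem D shows that it is empty.

### Method

We write a rational equivalence as a sum of linear equivalences on curves. Each of these moves in a Lagrangian family, and we glue the families by symplectic reduction. The difficulty is transversality. We obtain it by adding cancelling pairs of points on auxiliary curves, arranged according to von Staudt's ruler constructions.

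For Theorem D, we approximate arbitrary triangles of curves by higher Chow cycles. Both arguments start from Proposition 2.1 and are otherwise independent.

## 2. Preliminaries

Fix a very ample divisor $H$, and put $L=3H$ and $g=\dim|L|$. We use the following standard facts.

**Zero-cycles.** The group $\mathrm{CH}_0(X)$ is torsion free [Ro]. The set $Z(n)$ is a countable union of closed $\Omega$-isotropic subvarieties ([Mu], [V1, Chapter 10]). By Baire's theorem, a germ of $r$-dimensional complex submanifold contained in $Z(n)$ is a branch of one of them. In particular it is Lagrangian.

**Hyperplane sections.** By a *hyperplane section* we mean any member $C$ of any very ample complete linear system on $X$. Write $C^\circ$ for its smooth locus. Then $h^0(\mathcal O_C)=1$, the sheaf $\omega_C\cong\mathcal O_C(C)$ is globally generated, and $T_C|C|\cong H^0(C,\omega_C)$.

A set $S\subset X$ *determines* $C$ if $C$ is the only member of $|C|$ containing $S\cap C^\circ$. Equivalently, no nonzero section of $\omega_C$ vanishes on $S\cap C^\circ$. In that case a finite subset of $S\cap C^\circ$ already determines $C$.

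**Betti maps.** A holomorphic section of a family of abelian varieties is locally a real linear combination of a basis of periods. The coefficients form its real analytic *Betti map* (see [ACZ]). The section takes a torsion value exactly where the coefficients are rational.

At a zero of the section, the differential of the Betti map is the derivative of the section, with values in the Lie algebra of the fibre. Sections with constant Betti map are holomorphic. Subtracting one shows that the differential has even rank at every point.

Call $p\in X$ a *star* if smooth branches of constant cycle curves pass through $p$ in infinitely many tangent directions. Let $\Sigma$ be the set of stars.

**Proposition 2.1.** *The set $\Sigma$ is dense in the classical topology.*

The use of multisections in the proof follows [BT], [Mac] and Voisin's appendix to [Huy].

*Proof.* By [CG, Theorem A], there are a non-isotrivial smooth family of genus one curves $\mathcal E\to B$ over a smooth connected curve and a dominant morphism $u:\mathcal E\to X$. We may assume that each fibre maps birationally onto its image.

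By [CGL], $X$ contains infinitely many rational curves. Their preimages give infinitely many irreducible multisections of gonality at most $\deg u$, all mapping to rational curves. After base change, we may take one of them as a zero section.

The new family again has infinitely many such multisections of bounded gonality. A torsion multisection of exact order $N$ dominates the modular curve $X_1(N)$, whose gonality tends to infinity with $N$ [Ab]. So one of our multisections is not torsion. After another base change it gives a non-torsion section $\sigma$.

On each fibre $\mathcal E_b$, the map $e\mapsto[u(e)]-c_X$ is a homomorphism to a torsion free group. It kills $\sigma(b)$ and all torsion points.

The monodromy has finite index in $\mathrm{SL}_2(\mathbb Z)$, so it fixes no non-torsion point of $(\mathbb R/\mathbb Z)^2$. Hence the Betti map of $\sigma$ is not locally constant, and it has rank two on a dense open set. Thus, for a dense set of $b\in B$, the section $\sigma$ meets a local torsion section $\tau$ transversally over $b$.

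For any local torsion section $\tau'$, the sections
$$\tau'+m(\sigma-\tau),\qquad m\in\mathbb Z,$$
pass through $\tau'(b)$ with distinct tangents, and their images consist of points of class $c_X$. The points $\tau'(b)$ are dense in $\mathcal E$. Those at which $u$ is étale map to stars. ∎

## 3. Gluing rational equivalences

A *configuration* is a finite list of *legs* $(n_i,x_i)_{i\in I}$, with $n_i\in\mathbb Z\setminus\{0\}$ and $x_i\in X$. Repetitions are allowed. A *pair at $q$* consists of the two legs $(1,q)$ and $(-1,q)$.

A *motion* of the configuration is a germ at $(x_i)$ of a complex submanifold $Y\subset X^I$ which has dimension $|I|$ and is contained in $Z(n)$. Its tangent space $TY$ at the base point is Lagrangian. A configuration is *mobile* if it has a motion. Concatenations of mobile configurations are mobile, by taking products.

Theorem B says that every configuration with $\sum n_i([x_i]-c_X)=0$ is mobile.

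**Lemma 3.1 (gluing).** *Let $Y$ be a motion. Suppose $I=E\sqcup A\sqcup A'$, with a bijection $a\mapsto a'$ from $A$ to $A'$ such that $x_{a'}=x_a$ and $n_{a'}=-n_a$. Assume that*
$$v\in TY,\quad v_E=0,\quad v_a=v_{a'}\ \text{for all }a\quad\Longrightarrow\quad v=0.\tag{1}$$
*Then $(n_e,x_e)_{e\in E}$ has a motion with tangent space*
$$\{v_E:\ v\in TY,\ v_a=v_{a'}\text{ for all }a\}.$$

*Proof.* Let $W=\{v:\ v_E=0,\ v_a=v_{a'}\}$. Its $\Omega$-orthogonal is the tangent space of $\Delta=\{y_a=y_{a'}\text{ for all }a\}$. Since $TY$ is Lagrangian, $TY\cap W=0$ implies that $Y$ and $\Delta$ are transversal. So $Y\cap\Delta$ is smooth of dimension $|I|-2|A|=|E|$. By (1), its projection to $X^E$ is an immersion. The image lies in $Z(n_E)$ because the other terms cancel. ∎

We say that the legs $a$ and $a'$ have been *glued*. The basic motions come from linear equivalence on curves, as do the correspondences in [To] and [KT].

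**Lemma 3.2.** *Let $C$ be a hyperplane section. Let $(n_i,x_i)$ be a configuration on $C^\circ$ whose points determine $C$, with $\mathcal O_C(\sum n_ix_i)\cong\mathcal O_C$. Then it has a motion $Y$ with the following property.*

(∗) *Suppose $v\in TY$ vanishes on a set of legs whose points determine $C$, and all other legs lie at one point $q$. Then the components of $v$ on those other legs lie in $T_qC$ and satisfy $\sum n_iv_i=0$.*

*Proof.* Put $\gamma=\dim|C|$. Let $W$ be the germ at $w=(C,x)$ of
$$\{(C',x')\in|C|\times X^I:\ x_i'\in C'\}.$$
It is smooth of dimension $\gamma+|I|$. Its tangent vectors are the $(\nu,v)$ with $\nu\in H^0(\mathcal O_C(C))$ such that $v_i$ has normal component $\nu(x_i)$.

On the universal curve $p:\mathcal C\to W$, the line bundle $\mathcal O(\sum n_ix_i')$ is trivial on the central fibre. By the exponential sequence, it is the exponential of a germ of section $\alpha$ of the rank $\gamma$ bundle $R^1p_*\mathcal O_{\mathcal C}$, with $\alpha(w)=0$.

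On vectors with $\nu=0$, the differential $d\alpha$ is that of the Abel–Jacobi map of $C$. Up to a nonzero constant, it is given by
$$d\alpha(0,v)(\theta)=\sum n_i\,\theta(v_i),\qquad\theta\in H^0(C,\omega_C).\tag{2}$$
This map is surjective, because no nonzero $\theta$ vanishes at all the $x_i$. So $\{\alpha=0\}$ is smooth of dimension $|I|$. On it, $\mathcal O_{C'}(\sum n_ix_i')$ is trivial, so $x'\in Z(n)$.

If $v$ vanishes on legs whose points determine $C$, then $\nu=0$. Hence $\{\alpha=0\}$ immerses into $X^I$, and its image is a motion. Property (∗) follows from (2), since $\omega_C$ is globally generated. ∎

**Lemma 3.3.** *The following operations preserve mobility.*

(a) *Deleting a leg at a star.*

(b) *Replacing two legs $(a,q),(b,q)$ with $a+b\ne0$ by the leg $(a+b,q)$.*

*Proof.* Let $Y$ be a motion.

(a) Let the leg be $(m,p)$. The space $\{u\in T_pX:(u,0,\dots,0)\in TY\}$ is isotropic, so it has dimension at most one. Choose a smooth branch of a constant cycle curve at $p$ whose tangent line meets this space in $0$. The branch is a motion of $(-m,p)$. Glue the two legs.

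(b) Put $\Lambda=\{u\in T_qX:(bu,-au,0,\dots,0)\in TY\}$. It is isotropic for $ab(a+b)\omega$, so $\dim\Lambda\le1$. Since $\Sigma$ is dense, there are $g-1$ stars which, together with $q$, determine a smooth $C\in|L|$ with $T_qC\cap\Lambda=0$.

Apply Lemma 3.2 to the legs $(-a,q),(-b,q),(a+b,q)$ together with a pair at each of these stars. Glue the first two legs to the given ones. By (∗), a vector as in (1) has components $(bu,-au)$ on the glued legs, with $u\in T_qC\cap\Lambda=0$. So (1) holds. Finally, delete the added pairs by (a). ∎

Part (b) does not cover the case $a+b=0$. To remove pairs we use the following notion.

**Definition.** Let $S\subset X$. An *$S$-probe at $q$* is a motion $Y$ such that:

- its configuration consists of a pair at $q$, the *inner legs*, and further pairs at points of $S$, the *outer legs*;
- every $v\in TY$ vanishing on the outer legs is zero.

Let $P(S)$ be the set of points admitting an $S$-probe.

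We have $S\subset P(S)$. Indeed, take two pairs at $q\in S$, and require each inner point to equal the outer point of opposite weight.

Suppose a mobile configuration contains a pair at $q\in P(S)$. We can *attach a probe* by gluing this pair to the inner legs. Condition (1) holds by the definition of a probe. The effect is to replace the pair by pairs at points of $S$.

Call a set $P\subset X$ *saturated* if it has the following property: whenever two hyperplane sections determined by $P$ are smooth and transversal at a common point $q$, we have $q\in P$.

**Proposition 3.4.** *The set $P(S)$ is saturated.*

*Proof.* Let $C_1,C_2,q$ be as in the definition. Choose finite sets $S_j\subset P(S)\cap C_j^\circ$ determining $C_j$. Lemma 3.2 gives a motion $Y_j$ of the configuration on $C_j$ consisting of a pair at $q$ and a pair at each point of $S_j$.

Take the product of $Y_1$, $Y_2$ and an $S$-probe for each point of $S_1$ and each point of $S_2$. Glue each probe to its pair. Also glue the leg $(-1,q)$ of $Y_1$ to the leg $(1,q)$ of $Y_2$. The unglued legs are a pair at $q$ and the outer legs of the probes.

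Let $v$ be a tangent vector of the product which agrees on glued legs and vanishes on all outer legs. It vanishes on the probes, hence on the pairs at $S_1$ and $S_2$. By (∗), its two remaining components in $Y_j$ are equal to one vector $u_j\in T_qC_j$. The last gluing gives $u_1=u_2$, so transversality gives $v=0$.

This proves (1), and it shows that the resulting motion is a probe. ∎

## 4. Saturated sets

**Proposition 4.1.** *Let $P\subset X$ be Zariski dense and saturated, and let $S_0\subset P$ be finite. Then $X$ has a model over an algebraically closed subfield $F\subset\mathbb C$ such that $S_0\subset X(F)\subset P$.*

*Proof.* **Step 1: projections.** Embed $X$ by $|L|$. A general projection to $\mathbb P^2$ is finite and is étale at the points of $S_0$. By [CF, Theorem 1.1], its ramification curve is smooth, and a fibre contains at most two simple ramification points or one double ramification point. Thus its differential is nowhere zero, and the nonreduced part of each fibre has length at most $4$.

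The members of $|L|$ determined by $P$ are Zariski dense in $|L|$. This is because $P^g$ is dense in $X^g$ and the span map $X^g\dashrightarrow|L|$ is dominant. So there is a basis $s_0,\dots,s_g$ of $H^0(L)$ such that each curve $\{s_i=0\}$ is determined by $P$ and each map
$$\pi_j=(s_0:s_1:s_j),\qquad 2\le j\le g,$$
has the properties above. Choose $p_0\in P$ at which all $\pi_j$ are étale and no $s_i$ vanishes. Rescale so that $p_0=(1:\dots:1)$.

Fix $\pi=\pi_j$ and let $U$ be its étale locus. For $a\in\mathbb P^2$, put $U_a=U\cap\pi^{-1}(a)$. This set is nonempty, since $\deg\pi>4$.

We claim that *the members of $|L|$ containing $U_a$ are exactly the pullbacks of lines through $a$.* By Bertini's theorem, the pullback $C$ of a general line through $a$ is smooth. The fibre over $a$ is a canonical divisor $U_a+\xi$ on $C$, with $\deg\xi\le4$. Since $L=3H$, the scheme $\xi$ imposes independent conditions on $K_C=L|_C$. Riemann–Roch gives
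$$h^0(K_C-U_a)=h^0(\xi)=1.$$
So the sections of $L$ vanishing on $U_a$ form a two-dimensional space. This proves the claim.

**Step 2: a subfield.** Put $Q=\pi(P\cap U)$. Call a line *good* if its pullback is determined by $P$. Saturation and the claim give, respectively:

1. If two distinct good lines meet at $a$, then $U_a\subset P$.
2. If $U_a\subset P$ and $b\in Q\setminus\{a\}$, then the line $ab$ is good.

The coordinate lines are good, so $U_a\subset P$ for the three coordinate points $a$. Any other $b\in Q$ lies on two distinct lines joining it to coordinate points, so $U_b\subset P$. Hence
$$P\cap U=\pi^{-1}(Q)\cap U.\tag{3}$$

It follows that every line joining two points of $Q$ is good, and that two distinct such lines meet in $Q$. Also, $Q$ contains the coordinate points and $(1:1:1)$. By von Staudt's classical constructions of the field operations, such a set is $\mathbb P^2(F_j)$ for a subfield $F_j\subset\mathbb C$.

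**Step 3: $F_j$ is algebraically closed.** Use the affine coordinates $(t,u)=(s_1/s_0,s_j/s_0)$. Let $f\in F_j[t]$ be irreducible, and let $\Gamma$ be the closure of the graph $u=f(t)$. After multiplying $f$ by a nonzero integer, we may assume that $\Gamma$ is not contained in the branch curve.

Then $\pi^*\Gamma$ is a reduced hyperplane section. By (3), each of its components contains infinitely many points of $P$. So it is determined by $P$.

Every root $\lambda$ of $f$ is simple. Thus $\pi^*\Gamma$ and $\{s_j=0\}$ meet transversally at the points of $U_{(\lambda,0)}$. By saturation $(\lambda,0)\in Q$, so $\lambda\in F_j$.

**Step 4: the model.** Let $U^*$ be the open set where $s_0\neq0$ and all $\pi_j$ are étale. By (3), the values of $s_1/s_0$ on $P\cap U^*$ lie in $F_j$. They include every $t\in F_j$ for which the line with first coordinate $t$ is not contained in $\pi_j(X\setminus U^*)$. So these values form a cofinite subset of every $F_j$, and all the $F_j$ equal one field $F$.

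The dense set $P\cap U^*$ therefore lies in $\mathbb P^g(F)$, so $X\subset\mathbb P^g$ is defined over $F$. Since $\pi$ is finite and defined over $F$, equation (3) becomes
$$P\cap U=X(F)\cap U.$$
In particular $S_0\subset X(F)$.

Finally, any $q\in X(F)$ is a transversal intersection point of two smooth members of $|L|$ which are defined over $F$ and meet $U$. Each contains infinitely many points of $P$, so each is determined by $P$. Hence $q\in P$. ∎

## 5. Rational equivalence on smooth curves

We need the following elementary moving lemma.

**Lemma 5.1.** *On a smooth projective surface over an algebraically closed field of characteristic zero, every rationally trivial zero-cycle is a sum of principal divisors on smooth very ample curves.*

*Proof.* Let $G$ be the group generated by these principal divisors. For divisors $A,B$, choose linearly equivalent divisors $A',B'$ without common components, each a difference of smooth very ample curves. Let $\langle A,B\rangle$ be the intersection cycle $A'\cdot B'$ modulo $G$. Changing one argument at a time shows that this is independent of the choices.

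For effective $A,B$ without common components, put
$$\delta(A,B)=A\cdot B-\langle A,B\rangle\pmod G.$$
This is symmetric and biadditive. It vanishes if one argument is smooth and very ample.

A principal divisor on an integral curve $A$ has the form $A\cdot B_1-A\cdot B_2$ with $B_1\sim B_2$. So it suffices to prove $\delta=0$.

We use induction on $\mu(A,B)$, the sum of those local intersection numbers that are at least $2$. Passing to components does not increase $\mu$. So assume that $A,B$ are integral, with equations $a,b$. Let $H$ be very ample.

*Suppose $\mu=0$.* Take a general $D=\{u=0\}\in|mH|$ with $m\gg0$, and a general section $v$ of $\mathcal O(B+D-A)$. Then $B+D$ meets $A$ transversally. The curve $B'=\{bu-av=0\}$ satisfies $A\cdot B'=A\cdot(B+D)$. It is therefore smooth along $A$, and it is smooth elsewhere by Bertini's theorem. Hence
$$\delta(A,B)=\delta(A,B')-\delta(A,D)=0.$$

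*Suppose $(A\cdot B)_p\ge2$.* Choose a smooth very ample curve $\Gamma$ through $p$ which is transversal to $A\cup B$ elsewhere. By symmetry, assume $(\Gamma\cdot A)_p\le(\Gamma\cdot B)_p$. For $m\gg0$, choose a smooth $D=\{u=0\}\in|mH|$ which contains $(\Gamma\cap A)\setminus\{p\}$, is transversal to $A$, and misses $A\cap B$.

Then $a|_\Gamma$ divides $bu|_\Gamma$. By Serre vanishing, the quotient lifts to a section $v$ on the surface. So $\operatorname{div}(bu-av)=\Gamma+B'$, where $B'$ is effective and does not contain $A$. We have
$$A\cdot B'=A\cdot B+A\cdot D-A\cdot\Gamma .$$
Thus $\delta(A,B')=\delta(A,B)$ and $\mu(A,B')<\mu(A,B)$. ∎

## 6. Proofs of Theorems A and B and Corollary C

*Proof of Theorem B.* Let $x\in Z(n)$. Choose a star $o$ and put $S=\Sigma\cup\{x_1,\dots,x_r\}$. By Propositions 2.1, 3.4 and 4.1, $X$ has a model over an algebraically closed field $F$ with
$$o,x_1,\dots,x_r\in X(F)\subset P(S).$$

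The cycle $z=\sum n_i(x_i-o)$ is rationally trivial over $\mathbb C$. By specialization, it is rationally trivial over $F$. Lemma 5.1 gives $z=\sum_j\operatorname{div}f_j$, with functions $f_j$ on smooth hyperplane sections $C_j$, all defined over $F$.

Form the following configurations.

- For each $j$, list the zeros and poles of $f_j$, with multiplicity, as legs of weight $\pm1$. Add pairs at enough points of $C_j(F)$ to determine $C_j$.
- For each $i$, take a *main leg* $(n_i,x_i)$ and $|n_i|$ legs $(-\operatorname{sgn}n_i,x_i)$. Choose a smooth hyperplane section over $F$ through $x_i$, and add pairs at enough of its $F$-points to determine it.

Each configuration is mobile by Lemma 3.2, and so is their concatenation. Its legs other than the main legs have weight $\pm1$ and lie in $X(F)$. As a cycle, their sum is
$$z-\sum n_ix_i=-\Big(\sum n_i\Big)o .$$
So they can be grouped into pairs and some legs at $o$.

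Attach an $S$-probe to every pair. By Lemma 3.3(a), delete all legs at stars other than main legs. What remains consists of the main legs and pairs at the points $x_i$.

Absorb each pair at $x_i$ into the main leg $(n_i,x_i)$ by two applications of Lemma 3.3(b). First absorb the leg with the sign of $n_i$, then the other, so that neither sum of weights is zero.

Thus $(n_i,x_i)_{1\le i\le r}$ is mobile. By §2, its motion is a branch of an $r$-dimensional subvariety contained in $Z(n)$. ∎

*Proof of Theorem A.* The first assertion is the case $r=1$, $n_1=1$ of Theorem B.

Suppose $X$ and $x$ are defined over $\overline{\mathbb Q}$. Proposition 4.1 gives a model with $X(F)\subset P(\Sigma)$, and $F\supset\overline{\mathbb Q}$. Since $X$ has no nonzero vector fields, the scheme of isomorphisms between two $F$-models is zero-dimensional. So the two models are identified over $F$, and $x\in P(\Sigma)$.

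Glue a smooth branch of a constant cycle curve at $x$ to the negative inner leg of a $\Sigma$-probe at $x$. Condition (1) holds by the definition of a probe. We get a motion $Y$ of $(1,x)$ together with legs at stars. No nonzero vector of $TY$ is supported on the leg $(1,x)$ alone.

Fix lines $\ell_1,\dots,\ell_m\subset T_xX$. We delete the other legs one at a time, preserving the conditions $TY\cap(\ell_k\oplus0)=0$.

Consider a leg at a star $p$. For each $k$, the space $TY\cap(\ell_k\oplus T_pX\oplus0)$ projects injectively onto an isotropic subspace of $T_pX$. In the proof of Lemma 3.3(a), choose a branch at $p$ whose tangent line also meets each of these $m$ subspaces in $0$. The conditions are then preserved.

We end with a branch at $x$ tangent to none of the $\ell_k$. So $x$ is a star. A curve has only finitely many branches at $x$, so $x$ lies on infinitely many constant cycle curves with a smooth branch there. ∎

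*Proof of Corollary C.* Write $\dim O_z=k-d$, where $d\ge0$ by Mumford's theorem. Voisin proved that then
$$z=[y_1]+\dots+[y_d]+(k-d)c_X$$
for some points $y_j$ [V2, Theorem 2.1].

Let $\sum x_i\in O_z$. Apply Theorem B to $(x,y)$, with weight $1$ on the $x_i$ and $-1$ on the $y_j$. It gives a subvariety of $X^k\times X^d$ of dimension $k+d$ through $(x,y)$. Every component of its fibre over $y$ has dimension at least $k-d$. This fibre maps finitely to $X^{(k)}$, with image in $O_z$. ∎

## 7. Proof of Theorem D

The potentials in Step 1 amount to metrics on flat line bundles. These were used in Lewis's twisted regulator [Le]; see also [Man]. Constant cycle curves allow us to pass from them to genuine higher Chow cycles.

Let $X$ be a K3 surface. Let $\eta$ be a closed real $(1,1)$-form with $\operatorname{reg}(\xi)[\eta]=0$ for all $\xi$. We must show that $\eta$ is exact.

**Step 1: two pairings.** By assumption, the formula
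$$\Phi\Big(\sum\operatorname{div}f_j\Big)=\sum\int_{A_j}\log|f_j|\,\eta$$
defines a homomorphism on the group of rationally trivial zero-cycles. Extend it $\mathbb Q$-linearly.

Taking $\xi=(A,2)$ shows that $\int_A\eta=0$ for every curve $A$. So on each smooth $C\in|L|$ we can write $\eta|_C=dd^c\varphi_C$, with $\varphi_C$ unique up to a constant. We normalize $dd^c$ so that $dd^c\log|f|$ is the current of $\operatorname{div}f$.

For a $\mathbb Q$-divisor $D=\sum m_pp$ of degree zero on $C$, put $\varphi_C(D)=\sum m_p\varphi_C(p)$. Green operators vary smoothly in smooth families, so $\varphi_C(p-q)$ is a $C^\infty$ function of $(C,p,q)$. Integration by parts gives
$$\Phi(D)=\varphi_C(D)\quad\text{if a nonzero multiple of }D\text{ is principal on }C.\tag{4}$$

**Step 2: continuity.** *If $R$ is a constant cycle curve and $p_0\in R$, then $p\mapsto\Phi(p-p_0)$ is continuous on the complement of a finite subset of $R$.*

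The generic point of $R$ is rationally equivalent to $p_0$ over $\overline{\mathbb C(R)}$ [Huy, Lemma 3.4 and Proposition 3.7]. Spread out such an equivalence over a finite étale cover $R'$ of an open subset of $R$.

After shrinking, it is given by smooth projective families of curves $\mathcal A_j\to R'$, maps $\nu_j:\mathcal A_j\to X$, and functions $f_j$ whose divisors are combinations of disjoint sections. The fibre integrals of $\log|f_j|\,\nu_j^*\eta$ are continuous on $R'$. Their sum is $\Phi(p-p_0)$.

**Step 3: auxiliary divisors.** *For $C$ in a classically dense open set of smooth members of $|L|$, there is a holomorphic family of degree zero divisors $s(C')$ on the curves $C'$ near $C$ such that:*

- *$s(C')$ is rationally trivial on $X$, and $\Phi(s(C'))$ is bounded;*
- *the Betti map of $C'\mapsto[s(C')]\in J(C')$ has invertible differential at $C$.*

By Proposition 2.1, the smooth curves $C_0\in|L|$ determined by $g$ stars $p_1,\dots,p_g$ are classically dense. At each $p_i$, choose smooth branches $R_i,R_i'$ of constant cycle curves, transversal to each other and to $C_0$. For $C'$ near $C_0$, let $r_i,r_i'$ be its intersection points with these branches. Put
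$$s(C')=\sum_{i=1}^g(r_i-r_i').$$
This cycle is rationally trivial on $X$, and $s(C_0)=0$.

The derivative of $[s]$ in a direction $\nu\in H^0(\mathcal O_{C_0}(C_0))$ is the functional
$$\theta\longmapsto\sum_i\theta(\dot r_i-\dot r_i'),\qquad\theta\in H^0(K_{C_0}).$$
The vector $\dot r_i-\dot r_i'\in T_{p_i}C_0$ is nonzero exactly when $\nu(p_i)\ne0$. Evaluation at $p_1,\dots,p_g$ is an isomorphism on $H^0(K_{C_0})$. So the derivative is injective. Since $\dim|L|=g=\dim J(C_0)$, it is invertible.

The Betti map therefore has invertible differential near $C_0$. The maps $r_i,r_i'$ are nonconstant. So by Step 2, $\Phi(s(C'))$ is continuous on a dense open subset of this neighbourhood. This proves the assertion.

**Step 4: triangles.** A *triangle* consists of distinct points $q_1,q_2,q_3$ and smooth curves $C_j\in|L|$ containing $q_{j-1}$ and $q_j$, with indices modulo $3$. Put $D_j=q_j-q_{j-1}$. We claim that every triangle satisfies
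$$h:=\sum_{j=1}^3\varphi_{C_j}(D_j)=0.\tag{5}$$

Triangles form an irreducible variety, on which $h$ is continuous. The map to $|L|^3$ is étale on the nonempty open set where $C_j$ and $C_{j+1}$ are transversal at $q_j$. So it suffices to treat a triangle $t_0$ in this open set whose three sides carry divisors $s_j$ as in Step 3. We use $(C_1,C_2,C_3)$ as coordinates near $t_0$.

Let $\beta_D$ and $\beta_s$ be the Betti maps, with values in $\mathbb R^{6g}$, of $(D_1,D_2,D_3)$ and $(s_1,s_2,s_3)$. The differential of $\beta_s$ at $t_0$ is invertible. Hence $\det(d\beta_D+\varepsilon\,d\beta_s)$ at $t_0$ is a nonzero polynomial in $\varepsilon$.

For all but finitely many $\varepsilon\in\mathbb Q$, the map $\beta_D+\varepsilon\beta_s$ is therefore a local diffeomorphism at $t_0$. It takes rational values at triangles arbitrarily close to $t_0$. At such a triangle, a multiple of each $D_j+\varepsilon s_j$ is principal on $C_j$. Since $\sum D_j=0$, equation (4) gives
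$$h=\varepsilon\sum_j\big(\Phi(s_j)-\varphi_{C_j}(s_j)\big).$$

The sum on the right is bounded near $t_0$ by a constant $K$ independent of $\varepsilon$. By continuity, $|h(t_0)|\le K|\varepsilon|$. Letting $\varepsilon\to0$ proves (5).

**Step 5: a global potential.** Any two distinct points $p,q$ lie on a smooth $C\in|L|$. By (5), the number $\psi(p,q)=\varphi_C(p-q)$ is independent of $C$, and
$$\psi(p,q)+\psi(q,q')=\psi(p,q')$$
for distinct $p,q,q'$. So $\psi(p,q)=\varphi(p)-\varphi(q)$ for a function $\varphi:X\to\mathbb R$.

This function is smooth, since for fixed $q$ the curve $C$ can locally be chosen to vary smoothly with $p\ne q$. The real $(1,1)$-form $\eta-dd^c\varphi$ restricts to zero on every smooth $C\in|L|$. The tangent lines of these curves are dense among all complex tangent lines of $X$. Hence $\eta=dd^c\varphi$, which proves surjectivity for K3 surfaces.

**Step 6: the remaining assertions.** For an abelian surface $A$, let $b:\widetilde A\to A$ be the blow-up of the two-torsion points. Let $\pi:\widetilde A\to\operatorname{Kum}(A)$ be the quotient map. Since $-1$ acts trivially on $H^2(\widetilde A,\mathbb R)$, the map $b_*\pi^*$ is surjective on real $(1,1)$-classes. The regulator commutes with pullback and proper pushforward. So surjectivity for $\operatorname{Kum}(A)$ implies it for $A$.

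Finally, suppose the surface is defined over $\overline{\mathbb Q}$. Choose finitely many complex cycles whose regulators form a basis, and spread them out over a smooth $\overline{\mathbb Q}$-variety. After shrinking it, their regulators vary continuously, as in Step 2. Algebraic points are classically dense, so specialization at a nearby algebraic point still gives a basis. ∎

## References

- [Ab] D. Abramovich, *A linear lower bound on the gonality of modular curves*, Int. Math. Res. Not. (1996), no. 20.
- [ACZ] Y. André, P. Corvaja, U. Zannier, *The Betti map associated to a section of an abelian scheme*, Invent. Math. 222 (2020).
- [BT] F. Bogomolov, Yu. Tschinkel, *Density of rational points on elliptic K3 surfaces*, Asian J. Math. 4 (2000).
- [BV] A. Beauville, C. Voisin, *On the Chow ring of a K3 surface*, J. Algebraic Geom. 13 (2004), 417–426.
- [CF] C. Ciliberto, F. Flamini, *On the branch curve of a general projection of a surface to a plane*, Trans. Amer. Math. Soc. 363 (2011); arXiv:0811.0467.
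- [CG] X. Chen, F. Gounelas, *Curves of maximal moduli on K3 surfaces*, Forum Math. Sigma 10 (2022), e36.
- [CGL] X. Chen, F. Gounelas, C. Liedtke, *Curves on K3 surfaces*, Duke Math. J. 171 (2022).
- [CL] X. Chen, J. D. Lewis, *The Hodge‑𝒟‑conjecture for K3 and Abelian surfaces*, J. Algebraic Geom. 14 (2005), 213–240.
- [Hua] J. Huang, *Elliptic constant cycle curves on Kummer surfaces*, arXiv:2506.06260.
- [Huy] D. Huybrechts, *Curves and cycles on K3 surfaces*, with an appendix by C. Voisin, Algebr. Geom. 1 (2014); arXiv:1303.4564.
- [KT] A. L. Knutsen, S. Torelli, *Brill–Noether loci of pencils with prescribed ramification on moduli of curves and on Severi varieties on K3 surfaces*, arXiv:2411.14562.
- [Le] J. D. Lewis, *Real regulators on Milnor complexes*, K-Theory 25 (2002), 277–298.
- [Mac] C. Maclean, *Chow groups of surfaces with $h^{2,0}\le1$*, C. R. Math. Acad. Sci. Paris 338 (2004).
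- [Man] K. Mansour, *Indecomposable cycles and the case of the twisted Hodge D conjecture*, arXiv:2311.17381.
- [MS] S. Müller-Stach, *Constructing indecomposable motivic cohomology classes on algebraic surfaces*, J. Algebraic Geom. 6 (1997).
- [Mu] D. Mumford, *Rational equivalence of 0-cycles on surfaces*, J. Math. Kyoto Univ. 9 (1969).
- [Ro] A. A. Roitman, *The torsion of the group of 0-cycles modulo rational equivalence*, Ann. of Math. 111 (1980).
- [Sa] T. Sasaki, *Limits and singularities of normal functions*, arXiv:1809.05633.
- [To] S. Torelli, *Correspondences acting on constant cycle curves on K3 surfaces*, Math. Z. 312 (2026), article 17.
- [V1] C. Voisin, *Hodge Theory and Complex Algebraic Geometry II*, Cambridge University Press, 2003.
- [V2] C. Voisin, *Rational equivalence of 0-cycles on K3 surfaces and conjectures of Huybrechts and O'Grady*, in Recent Advances in Algebraic Geometry, Cambridge University Press, 2015; arXiv:1208.0916.
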